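# Birkhoff Coordinates for the NLS Equation below $L^2$

Claude

*Autonomous unpublished manuscript*

## 1 Overview

Let $q$ be a complex valued function on $\mathbb T=\mathbb R/\mathbb Z$, and let
$$L(q)=\begin{pmatrix}i&0\\0&-i\end{pmatrix}\frac{d}{dx}+\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}$$
be its Zakharov–Shabat operator. This is the Lax operator of the defocusing NLS equation $iq_t=-q_{xx}+2|q|^2q$, with Hamiltonian $H=\int_0^1(|q'|^2+|q|^4)\,dx$. From its spectral data Grébert, Kappeler & Pöschel [GKP, GK] construct actions $I_n$ and angles $\theta_n$. They prove that the *Birkhoff map*
$$\Omega\colon L^2\to\ell^2,\qquad q\mapsto (z_n)_{n\in\mathbb Z},\qquad z_n=\sqrt{I_n}\,e^{-i\theta_n},$$
is a canonical, real analytic diffeomorphism. We determine how far this theorem extends below $L^2$.

Let $\ell^{s,p}$ be the space of sequences with $(\langle n\rangle^sz_n)\in\ell^p$, where $\langle n\rangle=(1+n^2)^{1/2}$. Let $FL^{s,p}$ be the space of distributions on $\mathbb T$ with Fourier coefficients in $\ell^{s,p}$. We write $h^s=\ell^{s,2}$, $H^s=FL^{s,2}$ and $FL^p=FL^{0,p}$.

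**Theorem 1.1.** *Let $s\le0$ and $2\le p<\infty$. The Birkhoff map extends to a homeomorphism $FL^{s,p}\to\ell^{s,p}$ if and only if either $s=0$, or $p=2$ and $s>-1/2$. More precisely:*

*(i) For $-1/2<s<0$ it extends to a homeomorphism of $H^s$ onto $h^s$. This map and its inverse are bounded on bounded sets. It is not Lipschitz, hence not analytic, on any neighbourhood of the origin.*

*(ii) For $2<p<\infty$ it extends to a real analytic diffeomorphism of $FL^p$ onto $\ell^p$.*

*(iii) If $s\le-1/2$, or if $s<0$ and $p>2$, then $\Omega$ or $\Omega^{-1}$ is discontinuous at the origin with respect to the norms of $FL^{s,p}$ and $\ell^{s,p}$.*

Below $L^2$ the mass may be infinite, and the equation has to be replaced by its Wick ordered version
$$iq_t=-q_{xx}+2\Big(|q|^2-2\int_0^1|q|^2\,dx\Big)q.\tag{1.1}$$
On $L^2$ the two flows differ by a phase factor, and both are global and continuous by Bourgain [Bo].

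**Theorem 1.2.** *For $-1/2<s<0$ the flow of (1.1) extends uniquely from $L^2$ to a continuous flow $\mathbb R\times H^s\to H^s$. In Birkhoff coordinates it has the form $z_n(t)=e^{-i\omega_n^*t}z_n(0)$, and every solution is almost periodic in time with values in $H^s$.*

So (1.1) is globally well posed in $H^s$, in the sense that smooth solutions converge locally uniformly in time whenever their initial values converge. We make no claim about uniqueness among distributional solutions. The range is sharp, since norm inflation occurs for $s\le-1/2$ [OW1].

### Earlier work

Molnar [Mo] extended $\Omega$ to $FL^p$, $2<p<\infty$, as a real analytic diffeomorphism onto an *open dense subset* of $\ell^p$; see also [KM, Theorem 2]. The new statement in (ii) is that this map is onto. We know of no earlier extension to negative Sobolev spaces. For KdV and Benjamin–Ono such extensions are used in [KT] and [GKT].

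Equation (1.1) is globally well posed in $FL^p$ by Oh & Wang [OW2]. In $H^s$, Guo & Oh [GO] obtained existence without uniqueness for $s>-1/8$, and Killip, Vişan & Zhang [KVZ] obtained a priori bounds for $s>-1/2$. The counterpart of our well-posedness statement on the line is due to Harrop-Griffiths, Killip & Vişan [HKV]. Recently Deya [De] constructed almost surely defined coordinates of Birkhoff type, and a flow, for white noise. White noise lies almost surely outside $H^{-1/2}$, so that result and ours concern disjoint sets of data. His inverse theorem also combines harmonic measure with a Liouville argument.

We use several ideas from elsewhere. The integration over the spectral parameter in section 2 is that of [KVZ], and the Galilean shifts in section 8 follow [OW2]. Estimating the slits of a comb by a Dirichlet integral is the method of Korotyaev [K1, K2]. The Abel map in terms of harmonic measure goes back to Sodin & Yuditskii [SY]; see [BLY, FLLZ] for canonical systems and Dirac operators. Lemma 4.1 is in the spirit of Benedicks [Be].

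### Notations and known facts

Let $q\in L^2$. The following facts are taken from [GKP, GK], and those on the quasimomentum from [MO, K1, K2]. We write $\lambda=\xi+i\eta$, and $\mathbb C_+$ for the upper half plane.

*Spectra.* Let $M(\lambda)=\begin{pmatrix}m_1&m_2\\m_3&m_4\end{pmatrix}$ be the Floquet matrix of $L(q)$. It is entire with determinant one, and $m_4(\bar\lambda)=\overline{m_1(\lambda)}$, $m_3(\bar\lambda)=\overline{m_2(\lambda)}$. Put
$$\Delta=m_1+m_4,\qquad\delta=m_2+m_3,\qquad\chi=(m_3+m_4-m_1-m_2)/2i.$$
The roots of $\Delta^2-4$ are real and satisfy $\lambda_{n-1}^+<\lambda_n^-\le\lambda_n^+$ and $\Delta(\lambda_n^\pm)=2(-1)^n$. The gap $G_n=[\lambda_n^-,\lambda_n^+]$ has length $\gamma_n$ and is called *open* if $\gamma_n>0$. The spectrum on the line is $E=\mathbb R\setminus\bigcup_n(\lambda_n^-,\lambda_n^+)$.

The roots of $\chi$ are the Dirichlet eigenvalues $\mu_n\in G_n$. They are simple, and $\delta^2(\mu_n)=\Delta^2(\mu_n)-4$. With $\pi_0=1$ and $\pi_n=n\pi$ otherwise,
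$$\Delta^2-4=-4\prod_{n}\frac{(\lambda_n^+-\lambda)(\lambda_n^--\lambda)}{\pi_n^2},\qquad \chi=-\prod_n\frac{\mu_n-\lambda}{\pi_n}.\tag{1.2}$$
Potentials with finitely many open gaps are smooth and dense in $L^2$.

*Quasimomentum.* One has $\Delta=2\cos k$, where $k$ maps $\mathbb C_+$ conformally onto $\mathbb C_+$ minus the vertical slits $[n\pi,n\pi+ih_n]$. It is continuous up to $\mathbb R$, maps $G_n$ onto the $n$-th slit, and satisfies $\operatorname{Re}k'>0$.

The function $v=\operatorname{Im}k$, extended by $v(\bar\lambda)=v(\lambda)$, is the logarithm of the spectral radius of $M$. It is subharmonic on $\mathbb C$, vanishes precisely on $E$, is harmonic off $E$, and satisfies $v\ge|\eta|$. Moreover $h_n=\max_{G_n}v$, and
$$k(\lambda)=\lambda+\frac1\pi\int_{\mathbb R}\frac{v(\xi)}{\xi-\lambda}\,d\xi,\qquad I_n=\frac2\pi\int_{G_n}v\,d\xi,\qquad\sum_nI_n=\|q\|_{L^2}^2.\tag{1.3}$$
For smooth $q$ also $H=\frac8\pi\int\xi^2v\,d\xi$.

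*Angles.* There are entire functions $\psi_n=-\frac2{\pi_n}\prod_{m\ne n}(\zeta_m^n-\lambda)/\pi_m$ with $\zeta^n_m\in G_m$ such that, for open gaps $G_m$,
$$\int_{G_m}\frac{(-1)^{m-1}\psi_n}{|\Delta^2-4|^{1/2}}\,d\xi=\pi\delta_{mn}.\tag{1.4}$$
If $G_n$ is open, then
$$\theta_n=\sum_m\int_{\lambda_m^-}^{\mu_m}\frac{\psi_n}{\sqrt{\Delta^2-4}}\,d\xi\pmod{2\pi},$$
where the root in the $m$-th term has the sign of $\delta(\mu_m)$. The discriminant is a function of the actions, with $\partial_{I_n}\Delta=-\psi_n/2$ where $I_n>0$. For finite gap potentials the NLS flow is $z_n(t)=e^{-it\,\partial_{I_n}H}z_n(0)$.

*Symmetries.* With $T_jq=e^{2\pi ijx}q$,
$$z_n\big(e^{i\alpha}q(\cdot+x)\big)=e^{i\alpha-2\pi inx}z_n(q),\qquad I_n(T_jq)=I_{n+j}(q).\tag{1.5}$$
The first identity expresses the flows of mass and momentum. The second holds because $L(T_jq)$ is conjugate to $L(q)-\pi j$.

## 2 Basic Estimates

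Fix $0<\sigma<1/2$. In this section all constants depend only on $\sigma$. For $\kappa\ge1$ put
$$|n|_\kappa=(\kappa^2+\pi^2n^2)^{1/2},\qquad\|q\|_{r,\kappa}^2=\sum_n|n|_\kappa^{2r}|\hat q(n)|^2,\qquad\varepsilon_\kappa(q)=\kappa^{\sigma-1/2}\|q\|_{-\sigma,\kappa},$$
and use the same notation for sequences. As $\kappa\to\infty$, $\varepsilon_\kappa$ decreases to zero uniformly on bounded subsets of $H^{-\sigma}$.

Let $q\in L^2$ and $\lambda\in\mathbb C_+$. Solutions of $Lf=\lambda f$ satisfy $(|f_1|^2-|f_2|^2)'=2\eta|f|^2$. Hence $w_+=f_1/f_2$ has modulus less than one for the Floquet solution with multiplier $e^{ik}$. The same is true of $w_-=f_2/f_1$ for the one with multiplier $e^{-ik}$. These *Weyl functions* are periodic in $x$ and analytic in $\lambda$. In terms of their values at $x=0$,
$$M=\cos k\,\mathrm{Id}+\frac{i\sin k}{1-w_+w_-}\begin{pmatrix}-1-w_+w_-&2w_+\\-2w_-&1+w_+w_-\end{pmatrix},\qquad\frac{\chi}{\sin k}=\frac{(1-w_+)(1-w_-)}{1-w_+w_-}.\tag{2.1}$$
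Also, $w_-(x)$ is the value of $w_+$ at $-x$ for the potential $\bar q(-x)$, which has the same norms as $q$.

At $\lambda=i\kappa$ the Riccati equation $w'=-2i\lambda w+iq+i\bar qw^2$ of $w_+$ takes the form
$$w=J(q+\bar qw^2),\qquad\widehat{Jf}(n)=\frac{\hat f(n)}{2(i\kappa+\pi n)}.\tag{2.2}$$

**Lemma 2.1.** *There is $\varepsilon_0>0$ with the following property. If $q\in H^{-\sigma}$ and $\varepsilon_\kappa(q)\le\varepsilon_0$, then (2.2) has a unique solution with $\|w\|_{1-\sigma,\kappa}\le\varepsilon_0\kappa^{1/2-\sigma}$. It satisfies $|w|\le1/2$, depends continuously on $q$, and determines $q$. If $q\in L^2$, then $w=w_+(\cdot,i\kappa)$ and $k(i\kappa)=i\kappa-\int_0^1\bar qw\,dx$, and*
$$\frac1\pi\int\frac{\kappa\,v(\xi)}{\kappa^2+\xi^2}\,d\xi=\frac12\sum_n\frac{\kappa|\hat q(n)|^2}{|n|_\kappa^2}+O\big(\varepsilon_\kappa^4(q)\big).\tag{2.3}$$

*Proof.* We have $\|Jf\|_{1-\sigma,\kappa}=\frac12\|f\|_{-\sigma,\kappa}$. By Lemma A.1, the right hand side of (2.2) is therefore a contraction of the stated ball if $\varepsilon_0$ is small. Its fixed point is continuous in $q$ and satisfies
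$$\|w\|_{1-\sigma,\kappa}\le\|q\|_{-\sigma,\kappa},\qquad\|w-Jq\|_{1-\sigma,\kappa}\le C\varepsilon_\kappa^2\|q\|_{-\sigma,\kappa},\qquad|w|\le C\varepsilon_0\le\tfrac12.$$
If two potentials have the same $w$, their difference $d$ solves $d=-\bar dw^2$. So $\|d\|_{-\sigma,\kappa}\le C\varepsilon_0^2\|d\|_{-\sigma,\kappa}$, and $d=0$.

For $q\in L^2$, the functions $f_2=\exp\int_0^x(i\lambda-i\bar qw)$ and $f_1=wf_2$ form a Floquet solution with $|f_1|<|f_2|$. Hence $w=w_+$, and the formula for $k$ holds modulo $2\pi$. It holds exactly, because the difference of its two sides is continuous in $\kappa$ and tends to zero as $\kappa\to\infty$. Finally,
$$\Big|\int_0^1\bar q\,(w-Jq)\,dx\Big|\le\kappa^{2\sigma-1}\|q\|_{-\sigma,\kappa}\|w-Jq\|_{1-\sigma,\kappa}\le C\varepsilon_\kappa^4.$$
Taking imaginary parts and using (1.3) gives (2.3). ∎

To pass from $v$ to the actions we have to locate the gaps.

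**Lemma 2.2.** *For $q\in L^2$, $\eta\ge0$ and $r>0$,*
$$|\operatorname{Re}k(\xi+i\eta)-\xi|\le r+C\int\frac{v(\xi')}{r+|\xi'-\xi|}\,d\xi'.$$
*In particular, $|\xi-n\pi|\le C\|q\|_{L^2}$ for $\xi\in G_n$.*

*Proof.* By continuity we may assume $\eta>0$. Let $\phi\ge0$ be a fixed smooth bump of integral one, rescaled to have support in $[\xi,\xi+r]$. Its Cauchy integral at $\xi'-i\eta$ is bounded by $C/(r+|\xi'-\xi|)$, uniformly in $\eta$. Since $\operatorname{Re}k(\cdot+i\eta)$ is increasing, its value at $\xi$ is at most its average against $\phi$. Inserting (1.3) gives the upper bound. A bump in $[\xi-r,\xi]$ gives the lower bound. For the last claim take $r=\|q\|_{L^2}$. ∎

**Proposition 2.3.** *After decreasing $\varepsilon_0$, there is $\varepsilon_1>0$ with the following property. Let $q\in L^2$ and $K\ge1$, and assume $\varepsilon_K(q)\le\varepsilon_0$ or $\varepsilon_K(\Omega q)\le\varepsilon_1$. Then $\varepsilon_K(q)\le\varepsilon_0$,*
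$$\|q\|_{-\sigma,K}^2\asymp\int(K^2+\xi^2)^{-\sigma}v\,d\xi\asymp\|\Omega q\|_{-\sigma,K}^2,\tag{2.4}$$
*and*
$$|\operatorname{Re}k(\xi+i\eta)-\xi|\le\tfrac12|\xi|+K,\qquad\eta\ge0.\tag{2.5}$$

*Proof.* First assume $\varepsilon_K(q)\le\varepsilon_0$. Integrate (2.3) against $\kappa^{-2\sigma}d\kappa$ over $[K,\infty)$, using
$$\int_K^\infty\frac{\kappa^{1-2\sigma}}{\kappa^2+\xi^2}\,d\kappa\asymp(K^2+\xi^2)^{-\sigma}.$$
The error term contributes at most
$$C\|q\|_{-\sigma,K}^4\int_K^\infty\kappa^{2\sigma-2}\,d\kappa\le C\varepsilon_0^2\|q\|_{-\sigma,K}^2.$$
This proves the first comparison in (2.4).

It follows that $\int v/(K+|\xi|)\,d\xi\le C\varepsilon_0^2$. So Lemma 2.2 with $r=(K+|\xi|)/2$ gives (2.5). In particular $K+|\xi|\asymp K+|n|$ on $G_n$, and the second comparison follows from (1.3).

Now assume $\varepsilon_K(\Omega q)\le\varepsilon_1$. The path $q_\tau=\Omega^{-1}(\tau\Omega q)$, $0\le\tau\le1$, is continuous in $L^2$ and starts at zero. Wherever $\varepsilon_K(q_\tau)\le\varepsilon_0$, (2.4) gives $\varepsilon_K(q_\tau)\le C\varepsilon_1\le\varepsilon_0/2$. By continuity this holds along the whole path. ∎

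A bounded subset of $H^{-\sigma}$ or $h^{-\sigma}$ is relatively compact if and only if $\|\cdot\|_{-\sigma,K}\to0$ uniformly on it as $K\to\infty$. So we obtain the following.

**Corollary 2.4.** *A set $B\subset L^2$ is bounded in $H^{-\sigma}$ if and only if $\Omega(B)$ is bounded in $h^{-\sigma}$. The same holds for relative compactness.*

## 3 Singular Potentials

In sections 3 to 7, constants may also depend on a bound for the $H^{-\sigma}$-norms of the potentials involved. We fix $K$ so that $\varepsilon_K\le\varepsilon_0$ for all of them. By Proposition 2.3,
$$\int\langle\xi\rangle^{-2\sigma}v\,d\xi\le C,\qquad\langle\xi\rangle\asymp\langle n\rangle\quad\text{on }G_n.\tag{3.1}$$
Individual gaps and slits may be large. The next lemma shows that they are small on average.

**Lemma 3.1.** *For finite gap potentials, $v(\lambda)\le C(1+|\lambda|)$ and*
$$\sum_{|n|>N}\frac{h_n}{|n|}\le CN^{\sigma-1/2},\qquad N\ge1.$$

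*Proof.* On $\mathbb C_+$ the function $V=v-\eta$ is the Poisson integral of $v|_{\mathbb R}$. Let $B_r$ be the upper half disc of radius $r\ge1$ around zero. By (3.1),
$$\iint_{B_r}V\le Cr\int\frac{r^2\,v}{r^2+\xi^2}\,d\xi\le Cr^{1+2\sigma}.$$
The mean value inequality for the subharmonic function $v$ now gives the first claim.

On $\mathbb R$ we have $V=0$ on $E$ and $\partial_\eta V=-1$ off $E$. At the finitely many ends of open gaps, $\nabla V$ has only inverse square root singularities. Let $\phi$ be a cutoff function which is one for $|\lambda|\le r$ and zero for $|\lambda|\ge2r$, with $|\nabla\phi|\le C/r$. Green's formula gives
$$\iint_{\mathbb C_+}\nabla V\cdot\nabla(\phi^2V)=\int_{\mathbb R}\phi^2v\,d\xi.$$
Since $0\le V\le Cr$ on $B_{2r}$, we get
$$\iint_{B_r}|k'-1|^2=\iint_{B_r}|\nabla V|^2\le2\int\phi^2v\,d\xi+4\iint_{\mathbb C_+} V^2|\nabla\phi|^2\le Cr^{2\sigma}.$$
Let $\lambda(k)$ be the inverse map. Changing variables, we obtain the same bound for the integral of $|\lambda'-1|^2$ over $k(B_r)$.

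Put $a_n=\min(h_n,\pi)$. The rectangles $Q_n=(n\pi,n\pi+a_n)\times(0,h_n)$ are disjoint. By (2.5) and $\eta\le v$, those with $|n|\le N$ lie in $k(B_r)$ for $r=CN$.

The function $Y(k_1,k_2)=\operatorname{Im}\lambda(k_1+ik_2)$ vanishes on the left side of $Q_n$, and $|\nabla Y-(0,1)|=|\lambda'-1|$. For $h_n>0$ and $\varphi(k_2)=\sin(\pi k_2/h_n)$,
$$\frac{2h_n}\pi=\int_0^{h_n}(1-\partial_2Y)\varphi\,dk_2-\int_0^{h_n}Y\varphi'\,dk_2,\qquad|Y|\le\int_{n\pi}^{n\pi+a_n}|\partial_1Y|\,dk_1.$$
Integrating in $k_1$ yields $2a_nh_n/\pi\le(1+\pi)\iint_{Q_n}|\lambda'-1|$. By Cauchy–Schwarz, $a_nh_n\le C\iint_{Q_n}|\lambda'-1|^2$. Hence
$$\sum_{|n|\le N}\min(h_n^2,h_n)\le CN^{2\sigma}.$$
By Cauchy–Schwarz again, $\sum_{|n|\le N}h_n\le CN^{\sigma+1/2}$. The claim follows by dyadic summation. ∎

We now define the spectral data of a distribution by approximation. Quantities belonging to $q_j$ carry the index $j$.

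**Proposition 3.2.** *Let finite gap potentials $q_j$ converge to $q$ in $H^{-\sigma}$. Then $k_j$ and $w_{\pm,j}(0,\cdot)$ converge locally uniformly on $\mathbb C_+$, and $M_j$ and $v_j$ converge locally uniformly on $\mathbb C$. For each $n$ the numbers $\lambda_{n,j}^\pm$, $\mu_{n,j}$, $h_{n,j}$ and $I_{n,j}$ converge. All limits depend only on $q$, and the limit of $k_j$ determines the gaps together with their labels.*

*Proof.* By Lemma 2.1, $k_j$ and $w_{\pm,j}$ converge on $i[K,\infty)$. They take values in a half plane and in a disc, respectively, so Vitali's theorem gives convergence on $\mathbb C_+$.

The functions $1/(1-w_{+,j}w_{-,j})$ have positive real part and are bounded at $iK$. So they are bounded by $C_r/\eta$ on $B_r$. By (2.1), Lemma 3.1 and symmetry,
$$\log\|M_j(\lambda)\|\le C_r-\log|\eta|,\qquad|\lambda|\le r.$$
As the left hand side is subharmonic, the $M_j$ are locally uniformly bounded. Therefore they converge locally uniformly on $\mathbb C$, and so do the $v_j$.

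By (3.1) the limit $\Delta$ takes both values $\pm2$ on $\mathbb R$, so it has a real root $\xi_0$. Near $\xi_0$ each $k_j$ with large $j$ is a branch of $\arccos(\Delta_j/2)$. Convergence in $\mathbb C_+$ shows that this is eventually a fixed branch, which is determined by $k$. Hence $\xi_0$ eventually lies between $G_{n_0,j}$ and $G_{n_0+1,j}$ with a fixed $n_0$.

The limits of $\Delta_j^2-4$ and $\chi_j$ do not vanish identically, the latter by (2.1). Counting their roots from $\xi_0$, Hurwitz's theorem shows that $\lambda_{n,j}^\pm$ and $\mu_{n,j}$ converge. Then $h_{n,j}$ and $I_{n,j}$ converge as well. Interlacing two sequences shows that the limits depend only on $q$. ∎

We denote the limits by the usual letters. Since $\Delta(\lambda_n^\pm)=2(-1)^n$, the gaps stay disjoint. So $E$ is a locally finite union of intervals of positive length. The function $v\ge|\eta|$ is continuous, vanishes precisely on $E$ and is harmonic off $E$. The formula for $I_n$ in (1.3), the identities (2.1), the bounds (3.1) and Lemma 3.1 remain valid. In particular, $I_n>0$ if and only if $G_n$ is open.

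## 4 Harmonic Measure

Let $q\in H^{-\sigma}$ and $D=\mathbb C\setminus E$. All estimates on $D$ rest on one comparison.

**Lemma 4.1.** *Let $B$ be the open disc of radius $r$ around $\xi\in\mathbb R$. Let $u\le A$ be subharmonic on $B\cap D$, where $A\ge0$, and assume $\limsup u\le0$ at $E\cap B$. Then*
$$u(\xi+i\eta)\le\frac{2A}r\,v(\xi+i\eta),\qquad\xi+i\eta\in B\cap D.$$

*Proof.* The function $2v(\lambda)/r+\operatorname{Re}(\lambda-\xi)^2/r^2$ is harmonic on $D$ and nonnegative on $E$. At $\lambda=\xi+re^{i\alpha}$ it is at least $2|\sin\alpha|+\cos2\alpha\ge1$. Now apply the maximum principle. ∎

Taking $u=1$ on the disc with diameter $G_n$ gives $\gamma_n\le4h_n$. By Lemma 3.1, the series $\sum\gamma_n/\langle n\rangle$ thus has uniformly small tails. So the identity
$$\frac\chi{\sin k}=P(\lambda):=\prod_n\frac{\lambda-\mu_n}{\sqrt{\lambda-\lambda_n^-}\sqrt{\lambda-\lambda_n^+}},\qquad\lambda\in\mathbb C_+,\tag{4.1}$$
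which follows from (1.2) for finite gap potentials, holds on all of $H^{-\sigma}$.

Assume now that some gap is open, so that $D$ is a regular domain. Let $\nu(\lambda,\cdot)$ be its harmonic measure. Let $g$ be its Green's function, with singularity $-\log|\lambda-\mu|$ and extended by zero to $E$. For an open gap $G_n$ put
$$u_n(\lambda)=\nu\big(\lambda,E\cap[\lambda_n^+,\infty)\big).$$
This function is continuous on $\mathbb C$. On $E$ it is $0$ to the left of $G_n$ and $1$ to the right. By Lemma 4.1, applied to $u_n$ or $1-u_n$,
$$|u_n-\mathbf 1_{m>n}|\le\frac{2h_m}{\operatorname{dist}(G_m,G_n)}\quad\text{on }G_m,\ m\ne n.\tag{4.2}$$

**Lemma 4.2.** *For real $\mu$, real $\xi\ne\mu$ and complex $\lambda\ne\mu$,*
$$\int_{\mathbb R}g(\xi',\mu)\,d\xi'\le\pi v(\mu),\qquad g(\lambda,\mu)\le\frac{2v(\mu)}{|\lambda-\mu|},\qquad g(\xi,\mu)\le\frac{16\,v(\xi)v(\mu)}{(\xi-\mu)^2}.$$
*For finite gap potentials the first inequality is an equality.*

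*Proof.* The function $v-|\eta|$ is nonnegative on $D$, and its Laplacian there is $-2$ times Lebesgue measure on the gaps. By Riesz's decomposition it is the sum of $\frac1\pi\int g(\cdot,\xi')\,d\xi'$ and a nonnegative harmonic function. For finite gap potentials the latter is bounded and vanishes on $E$, so it is zero. This proves the first and the last claim.

Away from its logarithmic pole, $g(\cdot,\mu)$ is bounded. So in each half plane it is the Poisson integral of its boundary values, and its integral over any horizontal line is at most $\pi v(\mu)$. It is subharmonic on $\mathbb C\setminus\{\mu\}$, and averaging over the disc of radius $|\lambda-\mu|$ around $\lambda$ gives the second inequality. The third follows from the second and Lemma 4.1 with $r=|\xi-\mu|/2$. ∎

**Lemma 4.3.** *For real $\mu$ the function*
$$b_\mu(\lambda)=\frac1{\pi i}\int\frac{g(\xi,\mu)}{\xi-\lambda}\,d\xi,\qquad\lambda\in\mathbb C_+,$$
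*has real part $g(\cdot,\mu)$. If $G_n$ is open and $\xi\in G_n\setminus\{\mu\}$, then*
$$\operatorname{Im}b_\mu(\xi+i0)=\pi\big(u_n(\mu)-\mathbf 1_{\mu>\xi}\big).$$

*Proof.* The first claim is the Poisson formula. For $\mu\in E$ both sides of the second claim vanish, so let $\mu\in D$.

For fixed $\lambda\in\mathbb C_+$, the function $\zeta\mapsto g(\lambda,\zeta)+\log|\lambda-\zeta|$ is harmonic on $D$ and grows at most logarithmically. Represent its value at $\mu$ by the harmonic measure of $D\cap\{|\zeta-\mu|<r\}$. By Lemma 4.1 the circle has measure at most $2v(\mu)/r$, and $\nu(\mu,\{|\xi-\mu|>r\})$ obeys the same bound. Letting $r\to\infty$, we find that the two sides of
$$b_\mu(\lambda)=\int_E\big(\log(\lambda-\xi)-\log(\lambda-\mu)\big)\,\nu(\mu,d\xi)$$
have the same real part. Both are analytic and tend to zero as $\lambda\to i\infty$, so they are equal. Now take imaginary parts, noting that $\nu(\mu,\cdot)$ has no atoms. ∎

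**Lemma 4.4.** *Let $q_j\to q$ be as in Proposition 3.2, and let $G_n$ be an open gap of $q$. Then $u_{n,j}\to u_n$ locally uniformly on $\mathbb C$, and $g_j(\xi,\mu)\to g(\xi,\mu)$ for real $\xi\ne\mu$.*

*Proof.* Each compact subset of $D$ eventually lies in $D_j$. By Lemma 4.1, every $\xi_0\in E$ has a neighbourhood on which $|u_{n,j}-u_n(\xi_0)|\le Cv_j$ for large $j$. By Montel's theorem and $v_j\to v$, every subsequence of $(u_{n,j})$ therefore has a further subsequence converging locally uniformly on $\mathbb C$. The limit is bounded, harmonic on $D$ and equal to $u_n$ on $E$. So it is $u_n$.

If $\xi$ or $\mu$ is in $E$, then $g_j(\xi,\mu)\to0$ by Lemma 4.2. So let $\mu\in D$. By Lemmas 4.2 and 4.1, the $g_j(\cdot,\mu)$ are uniformly bounded away from $\mu$, and bounded by $Cv_j$ near each point of $E$. The functions $g_j(\cdot,\mu)+\log|\cdot-\mu|$ are harmonic and uniformly bounded on a fixed disc around $\mu$. Hence any subsequential limit differs from $g(\cdot,\mu)$ by a bounded harmonic function vanishing on $E$, that is, by zero. ∎

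## 5 Actions and Angles

Let $q$ be a finite gap potential with open gap $G_n$, and put $W_n=\psi_n/(2i\sin k)$ on $\mathbb C_+$. The factors belonging to collapsed gaps cancel, so $W_n=\pm i/\lambda+O(\lambda^{-2})$ at infinity. On $E$ this function is imaginary, and on $G_m$ it equals $(-1)^{m-1}\psi_n/|\Delta^2-4|^{1/2}$.

The real part of a primitive of $W_n$ is thus bounded, is locally constant on $E$, and extends harmonically across the gaps by even reflection. By (1.4) it is $\pi u_n$ up to a constant. Together with $\partial_{I_n}\Delta=-\psi_n/2$ this gives
$$W_n=\pi(\partial_\xi-i\partial_\eta)u_n,\qquad\partial_{I_n}k=\tfrac i2W_n.\tag{5.1}$$
Consequently,
$$\theta_n=\pi\sum_m\epsilon_m\big(u_n(\mu_m)-\mathbf 1_{m>n}\big)\pmod{2\pi},\qquad\epsilon_m=(-1)^{m-1}\operatorname{sgn}\delta(\mu_m).\tag{5.2}$$
If $\delta(\mu_m)=0$, then $\mu_m$ is an end point of $G_m$, and either sign may be taken for $\epsilon_m$.

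For $q\in H^{-\sigma}$ with $I_n>0$ we take (5.2) as the definition of $\theta_n$. The series converges absolutely by (4.2), (3.1) and Lemma 3.1. We put $z_n=\sqrt{I_n}e^{-i\theta_n}$, and $z_n=0$ if $I_n=0$.

**Proposition 5.1.** *The map $q\mapsto(z_n)$ is a continuous extension of $\Omega$ to a map $H^{-\sigma}\to h^{-\sigma}$.*

*Proof.* Let finite gap potentials $q_j$ converge to $q$. If $I_n(q)=0$, then $z_n(q_j)\to0$.

Otherwise, the series (5.2) for $q_j$ have uniformly small tails, and $u_{n,j}(\mu_{m,j})\to u_n(\mu_m)$ by Lemma 4.4. If $\mu_m$ is interior to $G_m$, then $\delta(\mu_m)\ne0$, so $\epsilon_{m,j}=\epsilon_m$ for large $j$. If it is an end point, the sign plays no role in the limit modulo $2\pi$. So $z_n(q_j)\to z_n(q)$ in all cases.

By Corollary 2.4 the sequence $(\Omega q_j)$ is relatively compact in $h^{-\sigma}$, so it converges in norm. Since finite gap potentials are dense in $H^{-\sigma}$ and in $L^2$, the claim follows. ∎

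We denote the extension again by $\Omega$.

**Proposition 5.2.** *Two potentials in $H^{-\sigma}$ with the same actions have the same quasimomentum, and hence the same gaps.*

*Proof.* Fix $\kappa>0$, and consider a finite gap potential with $I_n>0$. A positive harmonic function $u$ on $\mathbb C_+$ satisfies $|\nabla u|\le u/\eta$. For large positive $n$, Lemma 4.1 with centre $0$ and radius $\lambda_n^+$ gives $u_n(i\kappa)\le C_\kappa/\langle n\rangle$. For large negative $n$ the same holds for $1-u_n$. So by (5.1), for all $n$,
$$|\partial_{I_n}k(i\kappa)|\le C_\kappa/\langle n\rangle.$$

Given two finite gap potentials, join their actions by a straight segment. By Corollary 2.4 the corresponding potentials stay bounded in $H^{-\sigma}$. Hence
$$|k(i\kappa)-\tilde k(i\kappa)|\le C_\kappa\sum_n\frac{|I_n-\tilde I_n|}{\langle n\rangle}.$$
By Propositions 3.2 and 5.1 this inequality extends to all potentials in $H^{-\sigma}$. ∎

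## 6 Global Homeomorphism

The main step is that the angles determine the Dirichlet spectrum.

**Proposition 6.1.** *If $q,\tilde q\in H^{-\sigma}$ and $\Omega q=\Omega\tilde q$, then $\mu_n=\tilde\mu_n$ for all $n$.*

*Proof.* By Proposition 5.2 both potentials have the same gaps, and we may assume that one of them is open. On $\mathbb C_+$ define
$$b=\sum_m\big(\epsilon_mb_{\mu_m}-\tilde\epsilon_mb_{\tilde\mu_m}\big),\qquad l=\sum_m\log\frac{\lambda-\tilde\mu_m}{\lambda-\mu_m},\qquad\Psi=P\,e^{l/2}\sinh(b/2),$$
with $P$ given by (4.1) for $q$. We show that $\Psi$ extends to an entire function which must vanish.

*Growth.* Split the following integral at $|\xi|=|\mu|/2$. Lemma 4.2 and (3.1) give
$$\int\frac{g(\xi,\mu)}{\langle\xi\rangle}\,d\xi\le C\frac{v(\mu)}{\langle\mu\rangle}.$$
As $\sum h_m/\langle m\rangle<\infty$, the function $\pi ib$ is the Cauchy integral of a real density in $L^1(d\xi/\langle\xi\rangle)$. The same is true of $l$ and $\log P$, whose densities are supported on the gaps and bounded by $1$ and $1/2$, respectively. So $b$, $l$ and $\log P$ tend to zero as $\lambda\to i\infty$, and so does $\Psi$.

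Moreover, $P$ and $e^{l/2}$ have nonnegative real part, and $\operatorname{Re}b$ is a difference of positive harmonic functions. Hence $\Psi$ is of bounded type in $\mathbb C_+$.

*Boundary values.* Let $S$ be the discrete set of all points $\lambda_m^\pm$, $\mu_m$, $\tilde\mu_m$ belonging to open gaps. Near a point of $\mathbb R\setminus S$, each $b_{\mu_m}$ extends analytically by reflection, with $|\operatorname{Re}b_{\mu_m}|=g(\cdot,\mu_m)$. By Lemma 4.2 these real parts are uniformly summable there. So the series for $b$ converges uniformly near such a point, and $\Psi$ is continuous up to $\mathbb R\setminus S$.

On $E\setminus S$ the functions $P$ and $l$ are real and $b$ is imaginary, so $\Psi$ is imaginary. For $\xi\in G_n\setminus S$ with $G_n$ open, Lemma 4.3 and (5.2) give, modulo $2\pi$,
$$\operatorname{Im}b(\xi)\equiv\theta_n-\tilde\theta_n-\pi\epsilon_n\mathbf 1_{\mu_n>\xi}+\pi\tilde\epsilon_n\mathbf 1_{\tilde\mu_n>\xi}\equiv\pi\big(\mathbf 1_{\tilde\mu_n>\xi}-\mathbf 1_{\mu_n>\xi}\big)=\operatorname{Im}l(\xi).\tag{6.1}$$
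So $e^{(l\pm b)/2}$ is real there, while $P$ is imaginary. Thus $i\Psi$ is real on $\mathbb R\setminus S$ and extends analytically to $\mathbb C\setminus S$.

*Singularities.* We have
$$|\Psi|^2\le\prod_m\frac{|\lambda-\mu_m|e^{g(\lambda,\mu_m)}\;|\lambda-\tilde\mu_m|e^{g(\lambda,\tilde\mu_m)}}{|\lambda-\lambda_m^-|\,|\lambda-\lambda_m^+|}.$$
The numerators are locally bounded, and the tails of the product converge locally uniformly. So $\Psi=O(|\lambda-\xi_0|^{-1/2})$ at each $\xi_0\in S$, and all singularities are removable.

By Lemma A.2, $\Psi$ vanishes identically. Since $b(i\infty)=0$, so does $b$. If $\mu_n$ or $\tilde\mu_n$ is interior to $G_n$, the logarithmic poles of $\operatorname{Re}b$ can cancel only if $\mu_n=\tilde\mu_n$. If both are end points of an open gap, then (6.1) with $b=0$ shows that they coincide. For a collapsed gap there is nothing to prove. ∎

**Theorem 6.2.** *The map $\Omega\colon H^{-\sigma}\to h^{-\sigma}$ is a homeomorphism. It is bounded on bounded sets, and so is its inverse.*

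*Proof.* Suppose $\Omega q=\Omega\tilde q$. The first identity in (1.5) extends to $H^{-\sigma}$ by continuity. So $e^{i\alpha}q(\cdot+x)$ and $e^{i\alpha}\tilde q(\cdot+x)$ also have the same image, for all $\alpha$ and $x$. By Propositions 5.2 and 6.1 they have the same function $P$. In view of (2.1) and (4.1), the quantity
$$\frac{1+w_+w_--e^{i\alpha}w_+-e^{-i\alpha}w_-}{1-w_+w_-}\bigg|_{(x,\,iK)}$$
is therefore the same for $q$ and $\tilde q$, where $w_\pm$ are given by Lemma 2.1. Its Fourier coefficients in $\alpha$ determine $w_+(x,iK)$. So $q=\tilde q$ by Lemma 2.1, and $\Omega$ is one-to-one.

Given $z\in h^{-\sigma}$, its truncations are images of finite gap potentials. These form a relatively compact set by Corollary 2.4, and any limit point is mapped to $z$. So $\Omega$ is onto.

Finally let $\Omega q^{(j)}\to\Omega q$. Choose finite gap potentials $q_j$ with $q_j-q^{(j)}\to0$ and $\Omega q_j-\Omega q^{(j)}\to0$. By Corollary 2.4 they form a relatively compact set, and by injectivity their only limit point is $q$. So $\Omega^{-1}$ is continuous. The bounds follow from Corollary 2.4 by density. ∎

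## 7 Frequencies

For finite gap potentials the frequencies of (1.1) are $\omega_n^*=\partial_{I_n}H-4\|q\|_{L^2}^2$. The second term may be infinite on $H^{-\sigma}$. The symmetry of the Green's function makes its cancellation explicit.

**Lemma 7.1.** *For a finite gap potential with $I_n>0$, and $a=\lambda_n^-$,*
$$\omega_n^*=4\pi^2n^2-4(a-n\pi)^2+\frac4{\pi^2}\iint_{\mathbb R^2}\frac{(\xi-\mu)^2\,g(\xi,\mu)}{(\xi-a)(\mu-a)}\,d\xi\,d\mu.\tag{7.1}$$

*Proof.* By (5.1), $\partial_{I_n}v=\frac\pi2u_n'$ on the gaps. Since $v$ vanishes at their ends, the formula for $H$ gives
$$\partial_{I_n}H=4\int\xi^2u_n'\,d\xi.$$
The function $\rho=u_n-\mathbf 1_{(a,\infty)}$ has compact support in $\mathbb R$. Near $a$ we have $v(\xi)=O(|\xi-a|^{1/2})$, and by Lemma 4.2 the same bound holds for $g(\xi,\mu)$ with $\mu\in D$ fixed. So Lemma 4.3 at the point $a$ reads
$$\rho(\mu)=-\frac1{\pi^2}\int\frac{g(\xi,\mu)}{\xi-a}\,d\xi.$$
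By Lemma 4.2 and (1.3),
$$\int\rho\,d\mu=-\frac1\pi\int\frac{v(\xi)}{\xi-a}\,d\xi=a-k(a)=a-n\pi.$$
Integrating by parts, we therefore get
$$\int\xi^2u_n'\,d\xi=a^2-2\int\mu\rho\,d\mu=\pi^2n^2-(a-n\pi)^2+\frac2{\pi^2}\iint g(\xi,\mu)\,\frac{\mu-a}{\xi-a}\,d\xi\,d\mu.$$
As $g$ is symmetric, the last fraction may be replaced by its symmetrization
$$1+\frac{(\xi-\mu)^2}{2(\xi-a)(\mu-a)}.$$
The constant term contributes $\frac2{\pi^2}\iint g=\frac2\pi\int v=\|q\|_{L^2}^2$. ∎

*Proof of Theorem 1.2.* Put $\sigma=-s$. Let finite gap potentials $q_j$ converge to some $q\in H^{-\sigma}$ with $I_n(q)>0$. By Lemma 4.4 the integrands in (7.1) converge almost everywhere. By Lemma 4.2 they are bounded by $16F_j(\xi)F_j(\mu)$, where
$$F_j(\xi)=\frac{v_j(\xi)}{|\xi-a_j|}.$$

On the gaps $2\cosh v_j=|\Delta_j|$, and the $\Delta_j$ are uniformly Lipschitz on bounded sets. So $F_j\le C|\xi-a_j|^{-1/2}$ on bounded sets. By (3.1), $\int_{|\xi|>N}F_j\le CN^{2\sigma-1}$ for large $N$. The integrands are thus uniformly integrable with uniformly small tails, and $\omega_n^*(q_j)$ converges. Hence $\omega_n^*$ extends continuously to the open subset $\{I_n>0\}$ of $H^{-\sigma}$.

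The function $(t,q)\mapsto e^{-i\omega_n^*(q)t}z_n(q)$, taken to be zero where $I_n=0$, is then continuous on $\mathbb R\times H^{-\sigma}$. Its modulus does not depend on $t$. So these functions together form a continuous map into $h^{-\sigma}$. Composing with $\Omega^{-1}$ gives a continuous map $\mathbb R\times H^{-\sigma}\to H^{-\sigma}$.

This map is the flow of (1.1) on finite gap potentials. By density it is a flow, it agrees with Bourgain's flow on $L^2$, and it is the only continuous extension.

In $h^{-\sigma}$ each orbit is a uniform limit of trigonometric polynomials in $t$. It lies in a compact torus, on which $\Omega^{-1}$ is uniformly continuous. So the solution is almost periodic. ∎

## 8 Fourier Lebesgue Spaces

Let $2<p<\infty$, and choose $\sigma$ with $1-1/p<2\sigma<1$. Then $\ell^p\subset h^{-\sigma}$ and $FL^p\subset H^{-\sigma}$.

**Lemma 8.1.** *If $q\in L^2$ and $\|\Omega q\|_{\ell^p}\le R$, then $\|\hat q\|_{\ell^p}\le C(p,R)$.*

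*Proof.* By (1.5) and Hölder's inequality, for all $j\in\mathbb Z$,
$$e_j:=\varepsilon_K^2(\Omega T_jq)=K^{2\sigma-1}\sum_m|m|_K^{-2\sigma}I_{m+j}\le CK^{-2/p}R^2.$$
Fix $K=K(p,R)$ so that the right hand side is at most $\varepsilon_1^2$. Then Proposition 2.3 applies to every $T_jq$, and $\varepsilon_K^2(T_jq)\le Ce_j$.

Apply (2.3) to $T_jq$ with $\kappa=K$, and keep only the term $n=0$ of the sum. Using (2.5) to express the integral by the actions, we get
$$\frac{|\hat q(-j)|^2}{2K}\le C\sum_m\frac{K\,I_{m+j}}{|m|_K^2}+Ce_j^2.$$
The actions are bounded in $\ell^{p/2}$, hence so is the first term on the right. The sequence $|m|_K^{-2\sigma}$ lies in $\ell^{p/(p-1)}$. By Young's inequality, $(e_j)$ is therefore bounded in $\ell^p$, and $(e_j^2)$ is bounded in $\ell^{p/2}$. ∎

*Proof of Theorem 1.1 (ii).* By Molnar's theorem [Mo], stated as Theorem 2 in [KM], $\Omega$ has a real analytic extension $FL^p\to\ell^p$ which is one-to-one and a local diffeomorphism at every point. By density and continuity it is the restriction of the map of Theorem 6.2.

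Given $z\in\ell^p$, the preimages of its truncations converge in $H^{-\sigma}$ to $q=\Omega^{-1}z$. They are bounded in $FL^p$ by Lemma 8.1. So $q\in FL^p$ by Fatou's lemma, and the map is onto. ∎

## 9 Counterexamples

The following three propositions, together with Theorem 6.2, complete the proof of Theorem 1.1.

**Proposition 9.1.** *For $s\le-1/p$, the map $\Omega$ is discontinuous at the origin with respect to the norms of $FL^{s,p}$ and $\ell^{s,p}$.*

*Proof.* Fix $\epsilon>0$ and let $\zeta=e^{2\pi i/3}$. Let $Q$ be equal to $\epsilon\zeta^l$ on $[l,l+1)$ for $l=0,1,2$, and zero elsewhere. Put $q_N(x)=NQ(Nx)$ on $[0,1]$. Since $Q$ has integral zero,
$$|\hat q_N(n)|\le C\epsilon\min\big(|n|/N,\;N/|n|\big).$$
So $\|q_N\|_{FL^{s,p}}\le C\epsilon$, and for $s<-1/p$ this norm tends to zero as $N\to\infty$.

Let $\alpha(\lambda)$ be the upper left entry of the transfer matrix of $L(Q)$ over $[0,3]$. At $\lambda=0$ this matrix is the product of the three factors
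$$\begin{pmatrix}\cosh\epsilon&i\zeta^l\sinh\epsilon\\-i\bar\zeta^l\sinh\epsilon&\cosh\epsilon\end{pmatrix}.$$
As $1+\zeta+\zeta^2=0$, its off-diagonal entries have modulus $\sinh^3\epsilon$. Hence $|\alpha(0)|>1$.

For $q_N$ and real $\xi$ we have
$$m_1=e^{-i\xi(1-3/N)}\alpha(\xi/N),\qquad\Delta=2|m_1|\cos(\arg m_1).$$
So there is $c>0$, depending on $\epsilon$, such that for large $N$ and $|\xi|\le cN$ one has $|m_1|\ge1+c$ and $-2\le(\arg m_1)'\le-1/2$. Between any two consecutive roots of $\Delta$ in this window there is then an interval of length $c'$ on which $|\Delta|\ge2+c'$, with $c'>0$ independent of $N$.

Exactly one gap lies between two consecutive roots of $\Delta$. By Lemma 2.2, $G_n$ lies within $O(\sqrt N)$ of $n\pi$. We conclude that, for some $c''>0$ independent of $N$,
$$I_n(q_N)\ge c''\qquad\text{for }|n|\le c''N.$$
For $s<-1/p$ this shows that $\Omega q_N$ does not tend to zero. For $s=-1/p$ it shows that $\|\Omega q_N\|_{\ell^{s,p}}\to\infty$, however small $\epsilon$ is. ∎

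**Proposition 9.2.** *For $p>2$ and $-1/p<s<0$, the map $\Omega^{-1}$ is discontinuous at the origin with respect to the same norms.*

*Proof.* Let $Q\in C_c^\infty(0,1/2)$ have integral one, and consider $q=AQ$ with $A\to\infty$. By Gronwall's inequality, $h_n\le\|q\|_{L^1}\le CA$.

The gaps stay bounded. Indeed, for real $\xi$ the solution with $f(0)=(1,1)$ satisfies $f_1/f_2=e^{i\phi}$, where
$$\phi'=-2\xi+2\operatorname{Re}(qe^{-i\phi}),\qquad\phi(0)=0.$$
The function $y=-\partial_\xi\phi$ solves $y'=2+\beta y$ with $y(0)=0$, where $\beta$ is real and vanishes on $[1/2,1]$. Hence $y(1)\ge1$. The Dirichlet eigenvalues are the solutions of $\phi(1)\in2\pi\mathbb Z$, so consecutive ones are at most $2\pi$ apart. Thus $\gamma_n\le4\pi$.

It follows that $I_n\le CA$. Since $\sum I_n\le CA^2$, we get
$$\|\Omega q\|_{\ell^p}\le CA^{1/2+1/p}.$$
By Lemma 2.2 and the formula for $H$, also $\sum n^2I_n\le C\int(\xi^2+A^2)v\,d\xi\le CA^4$.

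Now take $N=\lceil A^{1/|s|}\rceil\ge A^p$. Then $\|T_Nq\|_{FL^{s,p}}\ge\langle N\rangle^sA$ stays away from zero. On the other hand, use (1.5) and treat the actions $I_m(q)$ with $|m|\le N/2$ and $|m|>N/2$ separately. This gives
$$\|\Omega T_Nq\|_{\ell^{s,p}}\le CN^sA^{1/2+1/p}+CA^2/N\le CA^{1/p-1/2}+CA^{2-p}\to0.\qquad∎$$

**Proposition 9.3.** *For $-1/2<s<0$, the map $\Omega\colon H^s\to h^s$ is not Lipschitz on any neighbourhood of the origin.*

*Proof.* The constant potential $A>0$ has $\Delta=2\cos\sqrt{\lambda^2-A^2}$, so $z_n(A)=0$ for $n\ne0$. Let $\varphi=(\alpha+i\beta)\cos2\pi x$ with real $\alpha,\beta$. By (1.5), $d_A\Omega(\varphi)$ is supported on $n=\pm1$. Hence
$$\|d_A\Omega(\varphi)\|_{\ell^2}^2=\lim_{\tau\to0}\tau^{-2}(I_1+I_{-1})(A+\tau\varphi).$$
This quantity is conserved by the linearization of NLS at $Ae^{-2iA^2t}$. In the rotating frame that linearization is
$$\dot\alpha=4\pi^2\beta,\qquad\dot\beta=-4(\pi^2+A^2)\alpha.$$
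It carries $\varphi_1=\cos2\pi x$ to $\varphi_2=i\Lambda\varphi_1$, where $\Lambda=(1+A^2/\pi^2)^{1/2}$. Since $\Omega$ is canonical,
$$\|d_A\Omega(\varphi_1)\|_{\ell^2}^2=\|d_A\Omega(\varphi_1)\|_{\ell^2}\|d_A\Omega(\varphi_2)\|_{\ell^2}\ge|\operatorname{Im}\langle\varphi_1,\varphi_2\rangle|=\Lambda/2.$$

By (1.5), the difference quotients of $\Omega\colon H^s\to h^s$ at $T_NA$ in the direction $T_N\varphi_1$ therefore have lower limit at least $c\Lambda^{1/2}$, with an absolute constant $c>0$. But $T_NA\to0$ in $H^s$ as $N\to\infty$, and $\Lambda$ is arbitrarily large. ∎

## Appendix: Two Lemmas

**Lemma A.1.** *For $0<\sigma<1/2$, $\kappa\ge1$ and $|r|\le1-\sigma$,*
$$\|\hat f\|_{\ell^1}\le C\kappa^{\sigma-1/2}\|f\|_{1-\sigma,\kappa},\qquad\|f\varphi\|_{r,\kappa}\le C\kappa^{\sigma-1/2}\|f\|_{1-\sigma,\kappa}\|\varphi\|_{r,\kappa}.$$

*Proof.* The first bound follows from Cauchy–Schwarz and $\sum_n|n|_\kappa^{2\sigma-2}\le C\kappa^{2\sigma-1}$. With Young's inequality it gives the second bound for $r=0$. Since $|n+m|_\kappa^{1-\sigma}\le|n|_\kappa^{1-\sigma}+|m|_\kappa^{1-\sigma}$, it also gives the case $r=1-\sigma$. The remaining cases follow by interpolation and duality. ∎

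**Lemma A.2.** *Let $\Psi$ be entire and of bounded type in both half planes. If $\Psi(i\eta)\to0$ as $\eta\to\pm\infty$, then $\Psi=0$.*

*Proof.* By Krein's theorem [RR, Chapter 6], such a function is of exponential type, and its type is the larger of the two numbers $\limsup_{\eta\to\infty}\eta^{-1}\log|\Psi(\pm i\eta)|$. So $\Psi$ is at most of minimal type and is bounded on a line. By the Phragmén–Lindelöf principle it is constant, hence zero. ∎

## References

[Be] M. Benedicks, Positive harmonic functions vanishing on the boundary of certain domains in $\mathbb R^n$. *Ark. Mat.* 18 (1980), 53–72.

[BLY] R. Bessonov, M. Lukić & P. Yuditskii, Reflectionless canonical systems, II. Almost periodicity and character-automorphic Fourier transforms. arXiv:2011.05266.

[Bo] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I. *Geom. Funct. Anal.* 3 (1993), 107–156.

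[De] A. Deya, Cubic NLS on the circle with white-noise initial data: a strong solution. arXiv:2612.12903.

[FLLZ] J. Fillman, L. Li, M. Lukić & Q. Zhou, Almost periodic solutions of the cubic defocusing nonlinear Schrödinger equation. arXiv:2508.01132.

[GKT] P. Gérard, T. Kappeler & P. Topalov, Sharp well-posedness results of the Benjamin–Ono equation in $H^s(\mathbb T,\mathbb R)$ and qualitative properties of its solutions. *Acta Math.* 231 (2023).

[GK] B. Grébert & T. Kappeler, *The defocusing NLS equation and its normal form.* European Mathematical Society, 2014.

[GKP] B. Grébert, T. Kappeler & J. Pöschel, Normal form theory for the NLS equation. arXiv:0907.3938.

[GO] Z. Guo & T. Oh, Non-existence of solutions for the periodic cubic NLS below $L^2$. arXiv:1510.06208.

[HKV] B. Harrop-Griffiths, R. Killip & M. Vişan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$. *Forum Math. Pi* 12 (2024).

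[KM] T. Kappeler & J.-C. Molnar, On the wellposedness of the defocusing mKdV equation below $L^2$. arXiv:1606.07052.

[KT] T. Kappeler & P. Topalov, Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$. *Duke Math. J.* 135 (2006), 327–360.

[KVZ] R. Killip, M. Vişan & X. Zhang, Low regularity conservation laws for integrable PDE. *Geom. Funct. Anal.* 28 (2018), 1062–1090.

[K1] E. Korotyaev, Marchenko–Ostrovski mapping for periodic Zakharov–Shabat systems. *J. Differential Equations* 175 (2001), 244–274.

[K2] E. Korotyaev, Inverse problem and estimates for periodic Zakharov–Shabat systems. *J. Reine Angew. Math.* 583 (2005), 87–115.

[MO] V. A. Marchenko & I. V. Ostrovskii, A characterization of the spectrum of Hill's operator. *Mat. Sbornik* 97 (1975).

[Mo] J.-C. Molnar, *Features of the nonlinear Fourier transform for the dNLS equation.* Thesis, Universität Zürich, 2016.

[OW1] T. Oh & Y. Wang, On the ill-posedness of the cubic nonlinear Schrödinger equation on the circle. *An. Ştiinţ. Univ. Al. I. Cuza Iaşi Mat.* 64 (2018).

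[OW2] T. Oh & Y. Wang, Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces. arXiv:1806.08761.

[RR] M. Rosenblum & J. Rovnyak, *Topics in Hardy classes and univalent functions.* Birkhäuser, 1994.

[SY] M. Sodin & P. Yuditskii, Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions. *J. Geom. Anal.* 7 (1997), 387–435.
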